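\documentclass[a4paper, reqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\setenumerate{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\JJ}{\mathbf{J}}
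\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\title{On the sharpness of Cassels' bound for Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11F37}
\keywords{elliptic curves, isogeny, Tate--Shafarevich group, Cassels' formula, Heegner points}

\begin{document}

\begin{abstract}
Let $\phi:E'\to E$ be an isogeny of prime degree $p$ between elliptic curves over $\QQ$. In a family of quadratic twists defined by local conditions, Cassels' formula places a group $(\ZZ/p\ZZ)^t$ inside $\Sh(E'_d/\QQ)$ for every twist of rank zero. Under a genericity condition on $E[p]$, we prove that this subgroup is the whole $p$-primary part for infinitely many $d$. This determines the smallest $p$-primary part of $\Sh(E'/K)$ as $K$ runs over Heegner fields. It also shows that for every finite abelian group $G$ killed by $25$, by $7$, or by $13$, the group $G\times G$ is the corresponding primary part of the Tate--Shafarevich group of infinitely many elliptic curves over $\QQ$.
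\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper shows that the lower bound for Tate--Shafarevich groups which comes from an isogeny is attained in families of quadratic twists.

Let $E$ be an elliptic curve over $\QQ$ of conductor $N$, and let $K$ be an imaginary quadratic field in which the primes dividing $N$ split. Suppose that the Heegner point $P_K$ has infinite order. Gross and Zagier \cite{GZ} conjectured that
\begin{equation}\label{eq:GZ}
[E(K):\ZZ P_K]=u_K\cdot C\cdot M\cdot(\#\Sh(E/K))^{1/2},
\end{equation}
where $2u_K$ is the number of units of $K$, $C$ is the Tamagawa product and $M$ is the Manin constant. Byeon, Kim and Yhee \cite{BKY} proved that $\#E(\QQ)_{\mathrm{tors}}$ divides the right hand side. For curves with a point of order $3$ they used Cassels' formula to find elements of $\Sh(E/K)$ which exist for all the fields $K$ at once. Formula \eqref{eq:GZ} itself follows from the recent preprint \cite{OA}, and Manin's conjecture on $M$ is proved in \cite{CLN}. These results do not say what the groups $\Sh(E/K)$ are. In particular they leave open whether an isogeny forces more of $\Sh$ than Cassels' formula detects.

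We use the following notation.
\begin{itemize}
\item $p$ is an odd prime, and $E_d$ is the twist of $E$ by a square-free integer $d$.
\item $S$ is a finite set of primes containing those which divide $2pN$. A \emph{twist class} is the set of all $d$ with prescribed images in $\QQ_v^\times/\QQ_v^{\times2}$ for $v\in S\cup\{\infty\}$.
\item If $\phi:E'\to E$ is an isogeny of degree $p$, then $\hat\phi$ is its dual, and
\[
t(\phi)=\sum_v\ord_p\frac{\#\Coker\big(\phi:E'(\QQ_v)\to E(\QQ_v)\big)}{\#E'(\QQ_v)[\phi]}.
\]
\item (H) is the condition that some element of $\Gal(\overline\QQ/\QQ(\mu_{4p}))$ has two distinct eigenvalues on $E[p]$.
\end{itemize}
The root number of $E_d$ and the integer $t=t(\phi_d)$ are constant on a twist class. In the presence of $\phi$, condition (H) says that the square of the character of $E'[\phi]$ is non-trivial over $\QQ(\mu_{4p})$. It implies that no twist of $E$ or $E'$ has a rational point of order $p$.

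\begin{theorem}[Cassels \cite{Ca2}]\label{th:Cassels}
If neither $E$ nor $E'$ has a rational point of order $p$, then
\[
\dim_{\FF_p}\Sel^\phi(E'/\QQ)-\dim_{\FF_p}\Sel^{\hat\phi}(E/\QQ)=t(\phi).
\]
\end{theorem}

So if $t\ge0$, then $\Sh(E'_d/\QQ)$ contains $(\ZZ/p\ZZ)^t$ whenever $E_d$ has rank zero. The root number is $(-1)^t$, by the $p$-parity theorem \cite{DD}. Descent by an isogeny was used to prove that $\Sh[p]$ is unbounded over $\QQ$ by Cassels \cite{Ca1} for $p=3$, by Fisher \cite{Fi} for $p=5,7$, and by Matsuno \cite{Ma} for $p=13$. An upper bound is of a different nature, since it requires the Cassels--Tate pairing on a space of dimension $t$ to be non-degenerate. For $p=2$ such questions are answered by the work of Smith \cite{Sm}, which rests on the fact that twisting does not change $E[2]$.

\begin{maintheorem}
Let $\phi:E'\to E$ be an isogeny of degree $p$ over $\QQ$. Assume \textup{(H)}, and assume that $E[p]$ is not a direct sum of two Galois-stable lines. Then every twist class on which $t$ is even and non-negative contains infinitely many $d$ such that $L(E_d,1)\ne0$,
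\[
\Sh(E_d/\QQ)[p^\infty]=0\qquad\text{and}\qquad\Sh(E'_d/\QQ)[p^\infty]\simeq(\ZZ/p\ZZ)^t.
\]
\end{maintheorem}

For $p\ge7$ the second assumption always holds, as there is no rational cyclic isogeny of degree $p^2$. The case $t<0$ is then covered by exchanging the two curves.

\begin{corollary}\label{cor:groups}
Let $(p,e)$ be $(5,25)$, $(7,7)$ or $(13,13)$, and let $G$ be a finite abelian group killed by $e$. There are infinitely many elliptic curves over $\QQ$ of rank zero with $\Sh[p^\infty]\simeq G\times G$.
\end{corollary}

For odd $p$ we have $\Sh(E'/K)[p^\infty]\simeq\Sh(E'/\QQ)[p^\infty]\oplus\Sh(E'_d/\QQ)[p^\infty]$, where $K=\QQ(\sqrt d)$. Hence the Main Theorem answers the question raised above.

\begin{corollary}
Let $\phi$ be as in the Main Theorem, with $E$ of analytic rank one. Let $K$ run over the imaginary quadratic fields which are split at $S$ and for which $P_K$ has infinite order. Suppose that $t\ge0$ for the corresponding twists. Then $\Sh(E'/K)[p^\infty]$ always contains $\Sh(E'/\QQ)[p^\infty]\oplus(\ZZ/p\ZZ)^t$, and equality holds for infinitely many $K$.
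\end{corollary}

The proof applies equally when there is no isogeny, and we carry this case along.

\begin{theorem}\label{th:irr}
Suppose that $E[p]$ is irreducible and satisfies \textup{(H)}. Then every twist class of root number $+1$ contains infinitely many $d$ with $\Sel^p(E_d/\QQ)=0$.
\end{theorem}

Questions of this type were raised by Kolyvagin. For a given curve, Ono and Skinner \cite{OS} obtained twists with $\Sh[p]=0$ for all but finitely many $p$; see also \cite{Br} and \cite{Pr}.

\begin{remark}
Condition (H) fails for curves with a $3$-isogeny and for twists of curves with a rational point of order $p$. So the Main Theorem does not reach the torsion primes studied in \cite{BKY}. It also gives no density statement. Neither \cite{OA} nor \cite{CLN} is used below.
\end{remark}

Here is the plan of the proof. We consider those fields $K$ for which $P_K$ is least divisible by $p$, and call them minimal. In Part 1 (\S\ref{s:prelim1}--\S\ref{s:family}) we show that there are infinitely many. We then deform $T_pE$ in a Taylor--Wiles family with many parameters. Heegner points are the coefficients of a form of weight $3/2$, and this lets us arrange that the Heegner points of any given minimal fields are unit multiples of a single function $\theta$ on the family.

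In Part 2 (\S\ref{s:prelim2}--\S\ref{s:examples}) each of these fields whose twist has non-zero $p$-Selmer group gives a hypersurface in the family. Kolyvagin's argument shows that a fixed multiple of $\theta$ vanishes on it, and a suitable choice of Taylor--Wiles primes makes the hypersurfaces independent. The valuation of $\theta$ at the point $E$ then bounds their number. The method borrows patching from \cite{TW} (with ultrafilters, as in \cite{Sch}), Kohnen's operators from \cite{Koh}, and derived classes from \cite{Kol}. The use of commutators in \S\ref{s:primes} is modelled on the governing fields of \cite{Sm}.

\part{Heegner points in a family}

\section{Preliminaries for Part 1}\label{s:prelim1}

\subsection{Minimal fields}

Take a twist class of root number $+1$. Changing its sign at infinity gives a class of root number $-1$. By \cite[Theorem B]{FH}, the latter contains infinitely many twists of analytic rank one. We replace $E$ by one of them which is ramified at a prime $\ell_0\notin S$, and we enlarge $S$ accordingly. Until the end of \S\ref{s:proof} we may therefore assume the following.
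\begin{itemize}
\item $E$ has analytic rank one, and an element $\iota_0$ of the inertia group at $\ell_0\in S$ acts on $T=T_pE$ by $-1$.
\item The twist class is the set $\cD$ of negative square-free $D$ which are squares in $\QQ_\ell$ for all $\ell\in S$.
\item $E$ and $\cD$ satisfy the hypotheses of the Main Theorem or of Theorem \ref{th:irr}.
\end{itemize}
\emph{The symbol $O(1)$ always denotes a bound which depends only on $E$, $p$ and $S$.} We put $k=\FF_{p^2}$ and $\cO=W(k)$. We write $\chi$ for the cyclotomic character and $\tau$ for a complex conjugation.

Fix a parametrisation $X_0(N)\to E$ sending $\infty$ to $0$, and a generator $P$ of $E(\QQ)\otimes\ZZ_p\simeq\ZZ_p$. For $D\in\cD$ and $K=\QQ(\sqrt D)$, we have $P_K=c_DP$ with $c_D\in\ZZ_p$. Some $c_D$ is non-zero, by \cite{GZ} and \cite{FH}. Put $\mu=\min_D\ord_pc_D$, and call $D$ \emph{minimal} if $\ord_pc_D=\mu$. In that case $L(E_D,1)\ne0$. By \cite{Kol}, the group $\Sel^p(E_D/\QQ)=\Sh(E_D/\QQ)[p]$ then has even dimension. Both theorems will follow from the next one.

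\begin{theorem}\label{th:key}
There are infinitely many minimal $D$, and $\Sel^p(E_D/\QQ)=0$ for all but finitely many of them.
\end{theorem}

We record a consequence of the norm relations and of the action of the Atkin--Lehner involutions.
\begin{equation}\label{eq:mult}
\parbox{0.85\textwidth}{A $K$-rational divisor on $X_0(N)$, supported on Heegner points of $K$ of conductors prime to $N$, maps to a multiple of $P_K$ in $E(K)\otimes\ZZ_p$.}
\end{equation}

\subsection{Forms of weight $3/2$ modulo $p$}

Identify $\CC$ with $\overline\QQ_p$. Consider the holomorphic forms of weight $3/2$, of all levels, on the metaplectic cover of $\SL_2(\mathbf A)$. Let $\cM$ be the space of reductions of those Fourier expansions $\sum c(m)e^{2\pi imz}$ which are $p$-integral.

\begin{lemma}\label{lem:qexp}
\begin{enumerate}
\item For a prime $q\nmid2p$, the metaplectic group at $q$ acts on $\cM$.
\item Fix an open compact subgroup $K_S$ of the metaplectic group at $S$. The elements of $\cM$ which are reductions of $K_S$-invariant forms, and are fixed by $\SL_2(\ZZ_q)$ for all $q\notin S$, form a space of finite dimension.
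\end{enumerate}
\end{lemma}

\begin{proof}
(a) The group is generated by $\SL_2(\ZZ_q)$ and the upper unipotent matrices. The latter multiply Fourier coefficients by roots of unity. The former acts through matrices in $\SL_2(\ZZ)$ which are congruent to $1$ modulo a high power of $2p$. These preserve integrality by \cite[VII.3.12]{DR}, applied to the product of the form with $\sum e^{2\pi ij^2z}$.

(b) Such an element $h$ is fixed by a congruence subgroup $\Gamma$ depending only on $K_S$. Lift $h$ to a form $F$ on a subgroup $\Gamma'$ of index $j$. Then $\prod_{\Gamma'\backslash\Gamma}F^4|\gamma$ is a form of weight $6j$ on $\Gamma$ which reduces to $h^{4j}$. By Sturm's theorem \cite{St}, the order of vanishing of a non-zero $h$ is bounded in terms of $\Gamma$.
\end{proof}

Let $q\equiv1\pmod{4p}$ be a prime. Write $x(b)$ and $y(b)$ for the upper and lower unipotent elements at $q$, and put $w(b)=x(b)y(-1/b)x(b)$. On the vectors of $\cM$ fixed by the Iwahori subgroup at $q$, define
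\[
\sT_0=\sum_{b\bmod q}x(b)w(1),\qquad\sT_1=\sum_{b\bmod q}y(qb)w(1/q),\qquad\sU=\sT_0\sT_1=\sum_{b\bmod q^2}x(b)w(1)w(1/q).
\]
The image of $1+\sT_0$ is fixed by $\SL_2(\ZZ_q)$. The following is a local form of computations in \cite{Koh} and \cite{Br}.

\begin{lemma}\label{lem:Iwahori}
\begin{enumerate}
\item $\sT_0^2=\sT_1^2=1$.
\item Let $h=\sum_{m\in\ZZ}c(m)e^{2\pi imz}$ be Iwahori-fixed, with $c(m)=0$ whenever $\left(\frac mq\right)=-1$. Then $\sT_1h=\pm h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that a Borel subgroup of $\SL_2(\FF_q)$ acts on a vector by an even character $\eta$ with $\eta^2=1$. On this vector the operator of the big cell satisfies $\sT^2=q+\big(\sum_u\eta(u)\big)\sT$. For $\sT_0$ we have $\eta=1$. For $\sT_1$ we use the copy of $\SL_2(\ZZ_q)$ generated by $x(q^{-1}\ZZ_q)$ and $y(q\ZZ_q)$. Its diagonal element $w(u/q)w(1/q)^{-1}$ differs from $w(u)w(1)^{-1}$ by the Hilbert symbol $(u,q)$. So $\eta$ is the Legendre symbol. Since $q\equiv1\pmod p$, both squares equal $1$.

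(b) The Bruhat decomposition gives
\[
\sT_1h=w(1/q)h+\sum_{b\ne0}\left(\tfrac bq\right)x\big(1/(qb)\big)h.
\]
The first term is fixed by $x(q^{-1}\ZZ_q)$. So for $q\nmid m$ the $m$-th coefficient of $\sT_1h$ is $\gamma\left(\frac mq\right)c(m)$, where the Gauss sum $\gamma$ is $\pm1$ in characteristic $p$. Hence $\sT_1h-\gamma h$ is supported on multiples of $q$. It is therefore fixed by the whole second copy of $\SL_2(\ZZ_q)$. The diagonal elements act on it by the Legendre symbol, so it is zero.
\end{proof}

\subsection{Special divisors}\label{ss:divisors}

Let $n\ge1$, and let $Q$ be a finite set of primes $q\notin S$ with $q\equiv1\pmod{4p^{n+1}}$. Let $\Delta$ be the product of the quotients of order $p^n$ of the groups $\FF_q^\times$. Let $X_Q$ be the modular curve over $\QQ$ which classifies the following data:
\begin{itemize}
\item an elliptic curve $\mathcal E$ with a cyclic subgroup $C_N$ of order $N$;
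\item for each $q\in Q$, a subgroup $C_q$ of order $q$, and an isomorphism $C_q\to\mathcal E[q]/C_q$ up to $p^n$-th powers.
\end{itemize}
This is a geometrically connected Shimura curve for $\mathrm{PGL}_2$. It is a Galois covering of $X_0(N\prod q)$ with group $\Delta$. The covering is \'etale, because elliptic and parabolic elements map trivially to $\Delta$.

Besides $\Delta$ and the operators $T_\ell$ for $\ell\notin S\cup Q$, we use the correspondence $U_q$. It sends $(\mathcal E,C_q)$ to the sum of the pairs $(\mathcal E/C_q,C')$ with $C'\ne\mathcal E[q]/C_q$, the other data being transported.

Let $\mathcal N$ be the set of integers $m>0$ such that $-m\in\ZZ_\ell^{\times2}$ for all $\ell\in S$. For each of their residue classes modulo $4N$, fix a root of $X^2-X+(1+m)/4$ modulo $N$. For $m\in\mathcal N$ consider the isomorphism classes of tuples $(\mathcal E,C_N,(C_q),\xi)$ such that
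\begin{itemize}
\item $\xi$ is an endomorphism of $\mathcal E$ with $\xi^2=-m$;
\item $(1+\xi)/2$ is an endomorphism which acts on $C_N$ by the chosen root;
\item no $C_q$ is stable under $\xi$.
\end{itemize}
Since $\xi$ induces isomorphisms $C_q\to\mathcal E[q]/C_q$, each tuple gives a point of $X_Q$. The sum $Z_Q(m)$ of these points is a $\QQ$-rational divisor.

These are the special divisors attached to a Schwartz function $\Phi=\otimes\Phi_\ell$ on the matrices of trace zero. The factors at $S$ do not depend on $Q$. For $q\in Q$, the factor $\Phi_q$ is the characteristic function of the integral matrices whose lower left entry is the $p^n$-th power of a unit. The other factors are unramified.

We use the Gross--Kohnen--Zagier theorem \cite{GKZ} in the following form \cite{Bo}, \cite{YZZ}. \emph{The series $\sum Z_Q(m)e^{2\pi imz}$, with coefficients in $\Pic(X_Q-\{\mathrm{cusps}\})\otimes\CC$, is a holomorphic form of weight $3/2$. Its formation is equivariant for the Weil representation on $\Phi$.}

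\section{Existence of minimal fields}

In this section we prove the first half of Theorem \ref{th:key}.

\begin{proposition}\label{prop:infinite}
There are infinitely many minimal $D$.
\end{proposition}

\begin{proof}
Take $Q=\emptyset$, and write the image of $Z_\emptyset(m)$ in $E(\QQ)\otimes\ZZ_p$ as $c(m)P$. Then $c(|D|)=\pm2c_D$. By \eqref{eq:mult}, the series $p^{-\mu}\sum c(m)e^{2\pi imz}$ is integral. Its reduction $h\in\cM$ is non-zero, and is supported on the square classes of the $|D|$ with $D$ minimal.

Suppose that there are only finitely many of these. They are prime to $S$, so (H) gives a prime $q\equiv1\pmod{4p}$ outside $S$, modulo which all of them are non-zero squares, and with $a_q\not\equiv\pm2\pmod p$. We have $\sT_0h=qh=h$, and $\sT_1h=\pm h$ by Lemma \ref{lem:Iwahori}. Thus $\sU h=\pm h$.

In the Weil representation, $\sU$ sends an even function $\Phi_q$ supported on integral matrices to
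\begin{equation}\label{eq:U}
\xi\longmapsto\pm q^{1/2}\,\Phi_q(q\xi)\,\mathbf 1_{\ZZ_q}(\det\xi).
\end{equation}
The Hecke relation for Heegner divisors is $T_qZ(q^2m)=Z(q^4m)+qZ(m)$, where the conditions on $\xi$ at $S$ are rescaled along with $\xi$. It now gives $(\sU^2\mp a_q\sU+1)h=0$. Hence $a_q\equiv\pm2\pmod p$, a contradiction.
\end{proof}

\section{Heegner points at Taylor--Wiles levels}

From now on we assume that for each $q\in Q$ the Frobenius element has distinct eigenvalues on $E[p]$. Choose a root $\alpha_q\in\cO$ of $X^2-a_qX+q$. Then $\alpha_q\not\equiv\pm1\pmod p$.

Let $J_Q$ be the Jacobian of $X_Q$. Let $\JJ$ be the localisation of $J_Q(\overline\QQ)\otimes\cO$ at the maximal ideal
\[
\fm_Q=(p,\ T_\ell-a_\ell,\ U_q-\alpha_q,\ \delta-1:\ \ell\notin S\cup Q,\ q\in Q,\ \delta\in\Delta)
\]
of the Hecke algebra. Let $M_Q$ be the Tate module of $\JJ$, and $\TT$ the local Hecke algebra acting on it. By (H), some $T_\ell-\ell-1$ is a unit in $\TT$. So every divisor class has a projection to $\JJ$. Let $z(m)\in\JJ(\QQ)$ be the projection of $Z_Q(m)$.

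We recall three standard facts (cf. \cite{TW}).
\begin{enumerate}[label=(T\arabic*)]
\item $M_Q$ is free over $\cO[\Delta]$. The $T_\ell$-eigenspaces in $(M_Q)_\Delta\otimes\overline\QQ_p$ embed in those of $H_1(X_0(N),\overline\QQ_p)$. In particular the rank is $O(1)$.
\item For $\sigma\in G_\QQ$, the operator $\sigma+\chi(\sigma)\sigma^{-1}$ lies in $\TT$. It equals $T_\ell$ when $\sigma=\Fr_\ell$.
\item On $G_{\QQ_q}$ this operator is $\psi_q+\chi\psi_q^{-1}$ for a character $\psi_q$ with values in $\TT^\times$. By Hensel's lemma it determines $\psi_q$, and with it $U_q$ and the factor of $\Delta$ at $q$. So the operators in (T2) generate $\TT$.
\end{enumerate}
These do not require $E[p]$ to be irreducible. Freeness follows from the spectral sequence of the \'etale covering, in which $H_0$ and $H_2$ vanish after localisation. Forms which are special at $q$ do not occur, since $U_q=\pm1$ on them. Facts (T2) and (T3) are the Eichler--Shimura relation and local-global compatibility \cite{Car}.

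By (T2), $\iota_0+1$ is topologically nilpotent on $M_Q$. So $\JJ$ has no torsion over any field unramified at $\ell_0$.

\begin{proposition}\label{prop:bounded}
The $\TT$-module $Y\subset\JJ(\QQ)$ generated by all the $z(m)$ is generated by $O(1)$ of them.
\end{proposition}

\begin{proof}
By Nakayama's lemma it suffices to bound the dimension of $\Hom_k(Y/\fm_QY,k)$. An element of this space lifts to an $\cO$-linear map $l:Y\to\cO$, since $Y$ is free over $\cO$. The series $F_l=\sum l(z(m))e^{2\pi imz}$ is an integral form of weight $3/2$. (The cusps project to zero, by the Manin--Drinfeld theorem.) Its level at $S$ does not depend on $Q$. Its reduction $h$ determines the given element, and depends only on that element.

Let $q\in Q$. The function $\Phi_q$ is fixed by $x(\ZZ_q)$ and $y(q\ZZ_q)$. The diagonal units act on it by scaling $\xi$, and so act on the divisors through $\Delta$. Hence $h$ is fixed by the Iwahori subgroup at $q$.

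Next, the divisors attached to the function \eqref{eq:U} are $\pm q^{1/2}U_qZ_Q(m)$. Indeed, for a tuple $(\mathcal E_1,C_1,\xi)$ counted by that function, $q\xi$ is non-zero and nilpotent on $\mathcal E_1[q]$, with kernel $C_0\ne C_1$. The tuple $(\mathcal E_1/C_0,\mathcal E_1[q]/C_0,\xi)$ is then the unique tuple counted by $\Phi$ from which it arises under $U_q$. Therefore $\sU h=\pm\alpha_qh$, with a sign independent of $l$.

The operator $1+\sT_0$ is injective on this eigenspace of $\sU$. For if $\sT_0h=-h$, then $\sT_1h=\sT_0\sU h=\mp\alpha_qh$, and $\sT_1^2=1$ forces $h=0$. Operators at different primes commute. So the product of the operators $1+\sT_0$ over $q\in Q$ embeds our space in the one of Lemma \ref{lem:qexp}(b).
\end{proof}

Let $\pi_1$ and $\pi_2$ be the degeneracy maps sending $(\mathcal E,C_q)$ to $\mathcal E$ and to $\mathcal E/C_q$. We have $\pi_1U_q=q\pi_2$ and $\pi_2U_q=T_q\pi_2-\pi_1$. Composing the maps $\alpha_q\pi_2-\pi_1$ for $q\in Q$ with the parametrisation of $E$, we obtain a map
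\[
\lambda_Q:\JJ\to E(\overline\QQ)\otimes\cO
\]
with $\lambda_QU_q=\alpha_q\lambda_Q$. By \eqref{eq:mult},
\begin{equation}\label{eq:spec1}
\lambda_Q(z(m))\in p^\mu\cO P\qquad\text{for all }m\in\mathcal N.
\end{equation}

Suppose that the primes of $Q$ split in $K=\QQ(\sqrt D)$. Then $Z_Q(|D|)$ is the trace to $\QQ$ of a single point, defined over the ring class field $K[Q]$ of conductor $\prod q$. At each $q$ the maps $\pi_1$ and $\pi_2$ contribute factors $q-1$ and $a_q-2$. Since $\alpha_q(a_q-2)-(q-1)=(\alpha_q-1)^2$, we get
\begin{equation}\label{eq:spec2}
\lambda_Q(z(|D|))=\pm2\prod_{q\in Q}(\alpha_q-1)^2\cdot c_DP.
\end{equation}

\section{The family}\label{s:family}

Let $D_1,\dots,D_\nu$ be distinct and minimal, and put $K_i=\QQ(\sqrt{D_i})$. Suppose that for every $n$ we are given a set $Q_n$ as above. We assume that $Q_n$ consists of $g$ primes which split in all the $K_i$, where $g$ does not depend on $n$. Put
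\[
M_n=M_{Q_n}/p^n,\qquad L_n=\QQ\big(M_n,\ E[p^n],\ \sqrt{D_1},\dots,\sqrt{D_\nu}\big).
\]
For $h\in G_{L_n}$, let $z(m)(h)\in M_n$ be the value at $h$ of the Kummer cocycle of $z(m)$.

Fix a non-principal ultrafilter on the indices $n$. The words ``limit'' and ``almost all $n$'' refer to it. Let $\mathcal G=\prod_nG_\QQ$. This group acts on $T$ by taking limits, and it contains $G_\QQ$ diagonally. We use a basis of $T$ in which $\tau=\mathrm{diag}(1,-1)$. The bounds $O(1)$ below do not depend on $\nu$, the $D_i$, $g$ or the $Q_n$.

\begin{proposition}\label{prop:family}
There exist a complete Noetherian local domain $R$ over $\cO$, an $\cO$-homomorphism $\mathrm{ev}:R\to\cO$, a representation $\rho:\mathcal G\to\GL_2(R)$ specialising to $T\otimes\cO$ under $\mathrm{ev}$, and an element $\theta\in R$, with the following properties.
\begin{enumerate}
\item $\dim R\ge g-O(1)$ and $\ord_p\mathrm{ev}(\theta)=O(1)$.
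\item $R$ is topologically generated by the entries of $\rho$ and $O(1)$ further elements.
\item $\det\rho=\chi$ and $\rho(\tau)=\mathrm{diag}(1,-1)$. For $\ell\in S$, the restriction of $\rho$ to $G_{\QQ_\ell}$ is $T\otimes R$.
\item Let $A$ be a finite quotient of $R$. Over $A$, the representation $\rho$ is the limit of representations of $\Gal(L_n/\QQ)$ on $W=A^2$, unramified outside $S\cup Q_n$. For almost all $n$ there is an equivariant map $\lambda:M_n\to W$ and an $h_n\in G_{L_n}$ such that, for each $i$, the first coordinate of $\lambda\big(z(|D_i|)(h_n)\big)$ generates $\theta A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the elements $h_n$.} A suitable power of $\iota_0$ acts by $-1$ on $M_n$ and on $E[p^n]$, so it is central in $\Gal(L_n/\QQ)$. Hence $H^1(L_n/\QQ,E[p])=0$. The Kummer cocycle of $P$ therefore maps $G_{L_n}$ onto a submodule of $E[p^n]$ which is not contained in $pE[p^n]$. As $T\otimes\QQ_p$ is irreducible, this submodule contains $p^{O(1)}E[p^n]$. Choose $h_n$ so that the first coordinate of $P(h_n)$ has valuation $O(1)$.

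\emph{Step 2: patching.} View each $\cO[\Delta]$ as a quotient of $\Lambda=\cO[[y_1,\dots,y_g]]$, and choose bases of the modules $M_{Q_n}$. Taking limits of matrices, we obtain a free $\Lambda$-module $M_\infty$ of rank $O(1)$. It carries commuting actions of $\mathcal G$ and of sequences of Hecke operators. The maps $\lambda_{Q_n}$ give an equivariant map
\[
\lambda_0:M_\infty/(y_1,\dots,y_g)\to T\otimes\cO.
\]

Let $v_i\in M_\infty$ be the limit of $z(|D_i|)(h_n)$. Let $v'_1,\dots,v'_B$, with $B=O(1)$, be the corresponding limits for the generators given by Proposition \ref{prop:bounded}. By \eqref{eq:spec1} and \eqref{eq:spec2}, the first coordinates of the $\lambda_0(v_i)$ all have the same valuation, which is $O(1)$. The first coordinates of the $\lambda_0(v'_j)$ have at least this valuation. In particular $\lambda_0\ne0$.

\emph{Step 3: a neighbourhood of $E$.} Let $\mathcal H$ be the Henselian local ring of power series in $y_1,\dots,y_g$ over $\cO[1/p]$ which converge near the origin. Fix a polynomial in the $T_\ell$ whose kernel on $H_1(X_0(N),\QQ)$ is the plane belonging to $E$. By (T1), its generalised kernel on $M_\infty\otimes\mathcal H/(y_1,\dots,y_g)$ has dimension two, and $\lambda_0$ identifies it with $T\otimes\cO[1/p]$.

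By Hensel's lemma this kernel lifts to a direct summand of $M_\infty\otimes\mathcal H$. We obtain a representation $\rho:\mathcal G\to\GL_2(\mathcal H)$ with $\rho(\tau)=\mathrm{diag}(1,-1)$, and an equivariant $\Lambda$-linear map $\lambda:M_\infty\to\mathcal H^2$ lifting $\lambda_0$. Since $T\otimes\QQ_p$ is absolutely irreducible, Hecke operators act on $\mathcal H^2$ by scalars. So (T2) gives $\det\rho=\chi$.

Let $\theta_i$ and $\theta'_j$ be the first coordinates of $\lambda(v_i)$ and $\lambda(v'_j)$, and put $\theta=\theta_1$. Consider the following elements of $\mathcal H$:
\begin{itemize}
\item the entries of $\rho(\sigma)$, for $\sigma\in\mathcal G$;
\item the coordinates of the images under $\lambda$ of a basis of $M_\infty$;
\item the quotients $\theta'_j/\theta$, for $1\le j\le B$.
\end{itemize}
They lie in a finitely generated $\Lambda$-submodule of $\mathcal H$, and their constant terms lie in $\cO$. So for large $e$ they all lie in $\Lambda'=\cO[[y_1/p^e,\dots,y_g/p^e]]$. Let $R_0$ be the closed $\cO$-subalgebra of $\Lambda'$ which they generate. By (T3), it contains $\Lambda$. Let $\mathrm{ev}$ be evaluation at the origin.

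\emph{Step 4: properties of $R_0$.} The matrix $\rho(\sigma)$ depends continuously on the matrix of $\sigma$ on $M_\infty$. So modulo an open ideal of $R_0$, and for almost all $n$, the maps $\rho$ and $\lambda$ come from the Galois module $M_n$.

A continuous tangent vector of $R_0/p$ thus gives cocycles with values in the trace zero endomorphisms of $E[p]\otimes k$, unramified outside $S\cup Q_n$. Each prime of $Q_n$ adds at most one to the dimension of the space of such cocycles. Hence the tangent space has dimension at most $g+O(1)$. It follows that $R_0$ is a complete Noetherian local domain.

The completion of $R_0$ at $\Ker(\mathrm{ev})$ surjects onto $\cO[1/p][[y_1,\dots,y_g]]$. So $\dim R_0\ge g+1$.

By Proposition \ref{prop:bounded} and (T3), $\theta_i$ lies in the ideal $(\theta'_1,\dots,\theta'_B)$ in every finite quotient of $R_0$. So it does in $R_0$, and $\theta_i\in\theta R_0$. The quotient $\theta_i/\theta$ is a unit, because its value under $\mathrm{ev}$ is a unit.

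\emph{Step 5: the primes of $S$.} The groups $G_{\QQ_\ell}$ are topologically finitely generated. So the last condition in (c) amounts to $O(1)$ equations, all of which lie in $\Ker(\mathrm{ev})$. Let $R$ be the quotient of $R_0$ by a prime which is minimal over these equations and contained in $\Ker(\mathrm{ev})$. Krull's theorem gives $\dim R\ge g-O(1)$.
\end{proof}

\part{Selmer groups in the family}

\section{Preliminaries for Part 2}\label{s:prelim2}

\subsection{Selmer complexes}

Let $\chi_i$ be the character of $K_i$. Put $V=E[p]$ and $V_i=V\otimes\chi_i$. Let $\Sel(V_i)=\Sel^p(E_{D_i}/\QQ)$, and let $r_i$ be its dimension.

Let $A$, $n$ and $W$ be as in Proposition \ref{prop:family}(d). We form the Selmer complex \cite{Ne} of $W\otimes\chi_i$ with the following local conditions.
\begin{itemize}
\item At $\ell\in S$ we have $W\otimes\chi_i=T\otimes A$. We use the complex $[T\to Z^1_f]\otimes A$, where $Z^1_f$ is the group of cocycles whose class lies in $E(\QQ_\ell)\otimes\ZZ_p$.
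\item At the primes of $Q_n$ and those dividing $D_i$, the local cohomology vanishes and no condition is needed.
\item At all other primes we use the unramified condition.
\end{itemize}

This complex is $A$-flat and commutes with change of $A$. For $A=k$, its cohomology is $\Sel(V_i)\otimes k$ in degree $1$, the dual space in degree $2$, and zero otherwise. So it is represented by an $r_i\times r_i$ matrix with entries in the maximal ideal of $A$. By Poitou--Tate duality, the Pontryagin dual of the cokernel of this matrix is the Selmer group $\Sel(W_i^*)$ of
\[
W_i^*=\Hom(W\otimes\chi_i,\mu_{p^\infty})
\]
with the orthogonal local conditions.

The isomorphism class of the cokernel is the same for almost all $n$. By compactness there is an $r_i\times r_i$ matrix $\mathbf S_i$, with entries in the maximal ideal of $R$, which presents these cokernels for all $A$. We put $\delta_i=\det\mathbf S_i$.

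\subsection{The local condition at $p$}

The conductors at $p$ of the automorphic representations occurring in $J_Q$ are bounded, so only finitely many inertial types occur. Hence there is a finite extension $F$ of the completion of $\QQ_p^{\mathrm{ur}}$ over which $E$ and all the $J_Q$ are semistable \cite{Car}.

Call a finite $G_F$-module \emph{admissible} if it is a subquotient of a lattice in a semistable representation with Hodge--Tate weights in $\{0,1\}$. Liu \cite{Liu} proved that a lattice is semistable if all of its reductions modulo powers of $p$ are admissible.

\begin{lemma}\label{lem:local}
There is $c=O(1)$ with the following property. Let $J$ be a semistable abelian variety over $F$, and $u:J[p^n]\to E[p^j]$ a $G_F$-homomorphism. Let $\kappa\in H^1(\QQ_p,E[p^j])$ be a class whose restriction to $G_F$ is the image under $u$ of the Kummer class of a point of $J(F)$. Then $p^c\kappa$ comes from $E(\QQ_p)$.
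\end{lemma}

\begin{proof}
Call a class in $H^1(F,X)$ admissible if all finite quotients of the corresponding extension of $\ZZ_p$ by $X$ are admissible. Such classes form a group. The class $\kappa$ is admissible, as are the Kummer classes of $E$, because the Tate module of a semistable $1$-motive is semistable.

Write $H^1(\QQ_p,T)=(E(\QQ_p)\otimes\ZZ_p)\oplus\ZZ_p\kappa_0$. After multiplication by the order of $H^2(\QQ_p,T)$, the class $\kappa$ lifts to this group. If the coefficient of $\kappa_0$ has valuation $a<j$, then $p^a\kappa_0$ is admissible modulo $p^j$. Passing to a submodule of the extension, we see that $\kappa_0$ is admissible modulo $p^{j-a}$.

If $j-a$ could be arbitrarily large, then Liu's theorem would show that the extension defined by $\kappa_0$ is de Rham. This is impossible, since $H^1_g=H^1_f$ for $T\otimes\QQ_p$ \cite[Example 3.11]{BK}. So $j-a=O(1)$.
\end{proof}

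\section{Choice of the auxiliary primes}\label{s:primes}

In this section we assume that $r_i>0$ for all $i$, and we prove that the hypersurfaces $\delta_i=0$ can be made independent.

\begin{proposition}\label{prop:independent}
The number $g$ and the sets $Q_n$ can be chosen so that, for every $I\subset\{1,\dots,\nu\}$,
\[
\dim R/(\delta_i:i\in I)\le g-\#I+O(1).
\]
\end{proposition}

\subsection{First order variation}

In the case of the Main Theorem, put $V'=E[\hat\phi]$ and $V''=V/V'=E'[\phi]$. The local conditions of $V_i$ induce local conditions on the twists $V'_i$ and $V''_i$. These are orthogonal to each other, and they define the Selmer groups of $\hat\phi_{D_i}$ and $\phi_{D_i}$. If $V$ is irreducible, we put $V'=0$. Let
\[
a_i=\dim\Sel(V'_i),\qquad b_i=r_i-a_i.
\]
We say that $i$ is \emph{of the first kind} if $b_i>a_i$, and \emph{of the second kind} otherwise. In the second case $\dim\Sel(V''_i)=a_i+t$, by Theorem \ref{th:Cassels}.

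Let $\fg$ be the space of trace zero endomorphisms of $V$ which preserve $V'$. Let $H_Q$ be the first cohomology group of the Selmer complex of $\fg$ which is strict at $S$, unrestricted at $Q$, and unramified elsewhere. Each $q\in Q$ contributes at most one dimension, so
\[
\dim H_Q\le\#Q+O(1).
\]

We define spaces $\mathcal B_i^0\subset\mathcal B_i$ as follows.
\begin{itemize}
\item For $i$ of the first kind, $\mathcal B_i=\Sel(V_i)\otimes\Sel(V_i)$. The subspace $\mathcal B_i^0$ is spanned by the symmetric tensors and by $\Sel(V'_i)\otimes\Sel(V'_i)$.
\item For $i$ of the second kind, $\mathcal B_i=\Sel(V''_i)\otimes\Sel(V'_i)$ and $\mathcal B_i^0=0$.
\end{itemize}

The Weil pairing $e$ gives maps from $V_i\otimes V_i$ and from $V''_i\otimes V'_i$ to $\fg^*=\Hom(\fg,\mu_p)$. They send $v\otimes v'$ to $a\mapsto e(v,av')$, and the first of them is symmetric. The Selmer complex dual to that of $\fg$ is unrestricted at $S$ and strict at $Q$. At $q\in Q$ a Selmer cocycle $s$ is the coboundary of a unique vector $w_q$. So the cochains $\big(s\cup s',(w_q\cup s')_{q\in Q}\big)$ define a class of degree two in the dual complex. By Poitou--Tate duality we obtain a map
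\begin{equation}\label{eq:cup}
\textstyle\bigoplus_i\mathcal B_i\longrightarrow\Hom(H_Q,\FF_p).
\end{equation}

The transpose of this map describes the variation of the Selmer matrices. Indeed, let $a$ be a cocycle with values in $\fg$, unramified outside $S\cup Q$, which vanishes on the decomposition groups at $S$. It defines a deformation of $V$ over $\FF_p[\epsilon]/(\epsilon^2)$. The differential of the deformed Selmer complex is $d+\epsilon\,a\cup$. So up to sign, its first order term is the pairing whose value at $(s,s')$ is the image of $s\otimes s'$ under \eqref{eq:cup}, evaluated at $a$.

\begin{lemma}\label{lem:Chebotarev}
There are $g$ and sets $Q_n$ as in \textup{\S\ref{s:family}} such that, for $Q=Q_n$, the kernel of \eqref{eq:cup} is contained in $\bigoplus\mathcal B_i^0$.
\end{lemma}

\begin{proof}
Let $G$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$ and the primes dividing the $D_i$. Let $G_1\subset G$ be the subgroup acting trivially on $V$ and on all the $K_i$.

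Choose cocycles representing bases of the Selmer groups which occur in the $\mathcal B_i$. For $i$ of the first kind, we take $a_i$ of them with values in $V'_i$. These cocycles define a $G$-equivariant homomorphism
\begin{equation}\label{eq:onto}
G_1\longrightarrow\bigoplus_{\text{first kind}}\big((V'_i)^{a_i}\oplus V_i^{b_i}\big)\oplus\bigoplus_{\text{second kind}}\big((V''_i)^{a_i+t}\oplus(V'_i)^{a_i}\big).
\end{equation}
We claim that it is surjective. It suffices to check this on the largest semisimple quotient of the target. Since $V$ is irreducible or non-split, that quotient is obtained by replacing $V_i$ by $V_i/V'_i$. The simple modules which occur are absolutely simple, and they are pairwise non-isomorphic by (H) and by their ramification outside $S$. The classes belonging to any one of them are linearly independent. They remain so on $G_1$, because an inertia element at a prime dividing $D_i$ is central in $G/G_1$ and acts on $V_i$ by $-1$. This proves the claim.

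Take an element given by (H), and pass to its prime-to-$p$ part. Multiplying by inertia elements at the primes dividing the $D_i$, we obtain $\sigma_0\in G$ which fixes $\mu_{4p^\infty}$ and the $K_i$, and has distinct eigenvalues on $V$. The space $\fg^*/(\sigma_0-1)$ is a line. It is spanned by the image of the product of the two eigenvectors.

Let $\beta\in\bigoplus\mathcal B_i$ lie outside $\bigoplus\mathcal B_i^0$. Let $c_\beta$ be the corresponding sum of cup products, which is a $2$-cocycle of $G$ with values in $\fg^*$. Suppose that $\eta$ is a $1$-cochain of $G$ with $d\eta=c_\beta$. For $h,h'\in G_1$ define $\gamma$ by $hh'=h'h\gamma$. The element $\gamma$ acts trivially on $\QQ^{\mathrm{ab}}$, and all the chosen cocycles vanish on it. Moreover
\[
\eta(\gamma)=c_\beta(h',h)-c_\beta(h,h'),\qquad\eta(\sigma_0\gamma)=\eta(\sigma_0)+\sigma_0\eta(\gamma).
\]

Since $\beta\notin\bigoplus\mathcal B_i^0$, there are basis elements $s$ and $s'$, with $s$ not in $\Sel(V'_i)$, such that $s\otimes s'$ and $s'\otimes s$ have different coefficients in $\beta$. By \eqref{eq:onto} we can take $h$ on which only $s$ is non-zero, and $h'$ on which only $s'$ is non-zero. We can also take $s(h)$ and $s'(h')$ to be eigenvectors of $\sigma_0$ with different eigenvalues. Then $\eta(\gamma)\notin(\sigma_0-1)\fg^*$.

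Now suppose that $\sigma\in\{\sigma_0,\sigma_0\gamma\}$ is the Frobenius element at $q$. The value at $\sigma$ of the local cochain $\sum w_q\cup s'$ attached to $\beta$ is the same for the two choices of $\sigma$. So for one choice, say $\sigma_{\beta,\eta}$, the cochain $\eta$ differs from this local cochain by a non-zero class in $H^1_{\mathrm{ur}}(\QQ_q,\fg^*)$.

There are only finitely many pairs $(\beta,\eta)$. Let $g$ be their number. For each $n$ and each pair, we use Chebotarev's theorem to choose a prime $q\equiv1\pmod{4p^{n+1}}$ whose Frobenius element is close to $\sigma_{\beta,\eta}$. We take these primes distinct, and let $Q_n$ be the set which they form.

Suppose that some $\beta\notin\bigoplus\mathcal B_i^0$ is in the kernel of \eqref{eq:cup}. Then $c_\beta=d\eta$ for a cochain $\eta$, possibly ramified at $Q_n$, which agrees with the local cochains at $Q_n$ up to coboundaries. The local cochains are unramified. So $\eta$ vanishes on the inertia groups at $Q_n$, and it factors through $G$. This contradicts the choice of the prime attached to $(\beta,\eta)$.
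\end{proof}

\subsection{Proof of Proposition \ref{prop:independent}}

Choose the $Q_n$ as in Lemma \ref{lem:Chebotarev}.

We first pass to a quotient $\overline R$ of $R$. If $V$ is irreducible, put $\overline R=R/p$. Otherwise $V'$ is one of the two coordinate lines. Let $\mathfrak a\subset R/p$ be the ideal generated by the off-diagonal entries of $\rho$ which move this line, and put $\overline R=(R/p)/\mathfrak a$.

Write $\fm$ for the maximal ideal. For almost all $n$, the linear forms on $\mathfrak a/\fm\mathfrak a$ inject into the cocycles with values in $\Hom(V',V'')\otimes k$ which are unramified outside $S\cup Q_n$. Such cocycles are unramified at $Q_n$, because the Frobenius elements there act non-trivially on $\Hom(V',V'')$. So $\mathfrak a$ has $O(1)$ generators. It therefore suffices to prove the proposition for $\overline R$.

Let $A$ be the quotient of $\overline R$ by a high power of $\fm$, and fix a suitable $n$. Let $\mathfrak t$ be the tangent space of $\overline R$. By Proposition \ref{prop:family}(b) and (c), there is a linear map $\mathfrak t\to H_{Q_n}\otimes k$ whose kernel has dimension $O(1)$.

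We claim that for each $i$ there is a homogeneous polynomial $P_i$ of positive degree on the dual space of $\mathcal B_i$ with two properties.
\begin{enumerate}[label=(\roman*)]
\item $P_i$ does not vanish identically on the subspace $(\mathcal B_i^0)^\perp$.
\item The pull-back of $P_i$ to $\mathfrak t$ is congruent to a unit multiple of $\delta_i$ modulo $\fm^{1+\deg P_i}$.
\end{enumerate}

Suppose that $i$ is of the first kind. We take $P_i$ to be the determinant of a bilinear form on $\Sel(V_i)$. Then (ii) is the description of the first order term given above. The space $(\mathcal B_i^0)^\perp$ consists of the alternating forms for which $\Sel(V'_i)$ is isotropic. It contains a non-degenerate form, since $r_i$ is even and $a_i<r_i/2$.

Suppose that $i$ is of the second kind. Over $A$ the module $W$ has a stable line lifting $V'$. So its Selmer complex is an extension of the Selmer complexes of two characters. It is represented by a matrix
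\[
\begin{pmatrix}\mathbf M'&\mathbf B\\0&\mathbf M''\end{pmatrix}:A^{a_i}\oplus A^{a_i+t}\longrightarrow A^{a_i+t}\oplus A^{a_i},
\]
whose determinant is a unit multiple of $\delta_i$. The entries of $\mathbf M'$ and $\mathbf M''$ lie in $\fm$. Up to sign, their linear terms are the two maps given by one and the same pairing $\mathbf M$ between $\Sel(V''_i)$ and $\Sel(V'_i)$.

The reduction $\mathbf B_0$ of $\mathbf B$ is the Cassels--Tate pairing on $\Sel(V''_i)$, which is alternating (\cite{Ca2}; see also \cite{MS}). Its kernel is the image of $\Sel(V_i)$. So its rank is $a_i+t-b_i\ge t$. We take
\[
P_i(\mathbf M)=\det\begin{pmatrix}{}^{\mathrm t}\mathbf M&\mathbf B_0\\0&\mathbf M\end{pmatrix}.
\]
This has degree $2a_i>0$ and satisfies (ii). It is non-zero exactly when $\mathbf M$ is surjective and $\mathbf B_0$ is non-degenerate on the $t$-dimensional space $\Ker\mathbf M$. Such an $\mathbf M$ exists, since $t$ is even and $0\le t\le\operatorname{rank}\mathbf B_0$. This proves the claim.

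By Lemma \ref{lem:Chebotarev}, the image of $H_{Q_n}$ in the dual of $\bigoplus\mathcal B_i$ contains $\bigoplus(\mathcal B_i^0)^\perp$. On this subspace the $P_i$ are non-zero polynomials in disjoint sets of variables. So the cone $\{P_i=0:i\in I\}$ has codimension $\#I$ in it, and therefore has codimension at least $\#I$ in $H_{Q_n}$. Its inverse image in $\mathfrak t$ has dimension at most $g-\#I+O(1)$. By (ii), this inverse image contains the tangent cone of $\overline R/(\delta_i:i\in I)$. \qed

\section{Kolyvagin's argument}

In this section we show that the Heegner element $\theta$ controls all the matrices $\mathbf S_i$. Fix two elements of $G_\QQ$, one with non-zero upper right entry on $T$ and one with non-zero lower left entry. Let $\varepsilon\in R$ be the product of the corresponding entries of $\rho$.

\begin{proposition}\label{prop:Kolyvagin}
There is $c=O(1)$ such that $p^c\varepsilon\theta$ annihilates $\Coker\mathbf S_i$ for every $i$.
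\end{proposition}

\begin{proof}
Take $A$, $n$, $W$, $\lambda$ and $h_n$ as in Proposition \ref{prop:family}(d). Write $K=K_i$, $Q=Q_n$ and $L=L_n$. We must show that $p^c\varepsilon\theta s=0$ for every $s\in\Sel(W_i^*)$.

Let $x_1$ be a point of the divisor $Z_Q(|D_i|)$, and let $z\in\JJ(K)$ be the projection of its trace from $K[Q]$ to $K$. Then $z(|D_i|)=z+\tau z$.

\emph{Choice of a prime.} An inertia element at a prime dividing $D_i$ acts trivially on $M_n$ and by $-1$ on $W_i^*$. It is central in $\Gal(L/\QQ)$. This has two consequences. First, restriction to $G_L$ is injective on $H^1(\QQ,W_i^*)$. Second, the image of the homomorphism $(z(|D_i|),s):G_L\to M_n\times W_i^*$ is the product of its two projections. So for any $v\in s(G_L)$ there is $h\in G_L$ with
\[
s(h)=v,\qquad z(|D_i|)(h)=z(|D_i|)(h_n).
\]
Choose a prime $\ell$ whose Frobenius element $\Fr$ equals $\tau h$ in a large finite extension of $L$. Then $\ell$ is inert in $K$, and $p^n$ divides $\ell+1$. By (T2), $T_\ell$ kills $M_n=\JJ[p^n]$. So $T_\ell$ is divisible by $p^n$ as an endomorphism of $\JJ$.

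\emph{The derived class.} We recall the construction (cf. \cite{Kol}, \cite{Gr}). Let $x_\ell$ be a point in the support of $T_\ell x_1$. It is defined over the ring class field $K[Q\ell]$. Its trace to $K[Q]$ is $T_\ell x_1$, and it is congruent to $\Fr(x_1)$ at every place above $\ell$. Let $\sigma$ generate $\Gal(K[Q\ell]/K[Q])$, and put
\[
z_\ell=\sum_{\gamma}\sum_{j=1}^{\ell}j\,\gamma\sigma^jx_\ell\in\JJ(K[Q\ell]),
\]
where $\gamma$ runs over lifts of the elements of $\Gal(K[Q]/K)$. Then
\[
(\sigma-1)z_\ell=(\ell+1)\sum_\gamma\gamma x_\ell-T_\ell z.
\]
So $z_\ell$ is invariant modulo $p^n$ under $\Gal(K[Q\ell]/K)$. As $\JJ(K[Q\ell])$ has no torsion, the Kummer class of $z_\ell$ descends to a class $\kappa\in H^1(K,M_n)$. It is represented by
\[
\gamma\longmapsto(\gamma-1)\frac{z_\ell}{p^n}-\frac{(\gamma-1)z_\ell}{p^n}.
\]

Lift $\sigma$ to the inertia group at $\ell$, and let $z'$ be the reduction of a point with $p^nz'=z$. The first term of $\kappa(\sigma)$ reduces to zero. The second term reduces to
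\[
(T_\ell-(\ell+1)\Fr)z'=(\Fr-T_\ell)(\Fr^2-1)z',
\]
where we used $\Fr^2-T_\ell\Fr+\ell=0$. Hence $\kappa(\sigma)=\tau\cdot z(\Fr^2)$. Since $\Fr^2=(\tau h\tau)h$, it follows that
\[
(1+\tau)\kappa(\sigma)=(1+\tau)\,z(|D_i|)(h).
\]
Therefore the first coordinate of $\lambda(\kappa(\sigma))$ generates $\theta A$.

\emph{Reciprocity.} We pair $p^c\lambda(\kappa)$ with the restriction of $s$ to $K$, and we check that the local terms away from $\ell$ vanish.
\begin{itemize}
\item The primes of $S$ split in $K$. At those different from $p$, the group $H^1(K_v,T\otimes A)$ is killed by $p^{O(1)}$.
\item At $p$, the class $\kappa$ becomes a Kummer class over an unramified extension. Decompose the additive group of $A$ into cyclic groups, and apply Lemma \ref{lem:local} to $J_Q^2$. (The square accounts for the coefficient ring $\cO$.) It shows that $p^c\lambda(\kappa)$ lies in $E(\QQ_p)\otimes A$, which is orthogonal to $s$.
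\item At the primes of $Q$ and those dividing $D_i$, the class $s$ is locally trivial.
\item At the remaining primes other than $\ell$, both classes are unramified.
\end{itemize}
The same holds for all $A$-multiples of $p^c\lambda(\kappa)$. By global reciprocity the term at $\ell$ vanishes too. So $s(\Fr^2)=(1+\tau)v$ is orthogonal to $p^cA\,\lambda(\kappa(\sigma))$.

The $+1$ eigenspace of $\tau$ on $W_i^*$ is dual to the first coordinate line of $W$. Hence $p^c\theta(1+\tau)v=0$ for all $v\in s(G_L)$. The $A$-module generated by $p^c\theta s(G_L)$ is thus Galois-stable and contained in one eigenspace of $\tau$. Applying one of the two elements which define $\varepsilon$, and projecting to the other eigenspace, we see that $\varepsilon$ kills this module. As restriction to $G_L$ is injective, $p^c\varepsilon\theta s=0$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{th:key}]
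In view of Proposition \ref{prop:infinite}, it remains to bound $\nu$ when $D_1,\dots,D_\nu$ are distinct and minimal with all $r_i>0$. Choose the $Q_n$ as in Proposition \ref{prop:independent}, and put $\Theta=p^c\varepsilon\theta\in R$. Then $\ord_p\mathrm{ev}(\Theta)=O(1)$.

By Proposition \ref{prop:Kolyvagin}, $\delta_i$ divides $\Theta^{r_i}$. We have $\dim R\ge g-O(1)$. So by Proposition \ref{prop:independent} there is $c_1=O(1)$ such that a prime of height one in $R$ contains at most $c_1$ of the $\delta_i$. The same is true in the normalisation $\widetilde R$, which is finite over $R$.

Let $r$ be a common multiple of the $r_i$. Comparing valuations at the primes of height one, we find that
\[
\prod_{i=1}^\nu\delta_i^{\,r/r_i}\quad\text{divides}\quad\Theta^{rc_1}\quad\text{in }\widetilde R.
\]
Extend $\mathrm{ev}$ to a homomorphism $\widetilde R\to\overline\ZZ_p$. The entries of $\mathrm{ev}(\mathbf S_i)$ are divisible by $p$, so $\ord_p\mathrm{ev}(\delta_i)\ge r_i$. We conclude that
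\[
\nu\le c_1\ord_p\mathrm{ev}(\Theta)=O(1).\qedhere
\]
\end{proof}

Theorem \ref{th:irr} follows at once. In the case of the Main Theorem we have infinitely many $D$ with $L(E_D,1)\ne0$ and $\Sh(E_D/\QQ)[p^\infty]=0$. For these, $\Sh(E'_D/\QQ)[p^\infty]$ is killed by $\phi_D$. The Mordell--Weil groups are finite of order prime to $p$, so this group equals $\Sel^{\phi_D}(E'_D/\QQ)$. Also $\Sel^{\hat\phi_D}(E_D/\QQ)\subset\Sel^p(E_D/\QQ)=0$. By Theorem \ref{th:Cassels}, the dimension of $\Sel^{\phi_D}(E'_D/\QQ)$ is $t$. This proves the Main Theorem. \qed

\section{The primes $5$, $7$ and $13$}\label{s:examples}

In this section we prove Corollary \ref{cor:groups}.

We first recall the local terms of $t(\phi)$ from \cite[Lemma 3.8]{Sc}. At $\ell\ne p$ the term is $\ord_p\big(C_\ell(E)/C_\ell(E')\big)$, where $C_\ell$ is the Tamagawa number. The same formula holds at $p$ if $\phi$ is \'etale on N\'eron models. Since $p\ge5$, this number is zero unless the reduction is split multiplicative. The term at infinity is zero if the kernel has no non-zero real point.

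The curve $X_0(e)$ is a projective line. By Hilbert's irreducibility theorem with weak approximation, we can choose a rational point on it close to given points at finitely many primes, such that the last curve $E$ of the corresponding chain of isogenies satisfies the hypotheses of the Main Theorem. Indeed the geometric monodromy on $E[p]$ is, up to sign, a full Borel subgroup of $\SL_2(\FF_p)$.

At $p$ we take the point close to the cusp where the isogenies are \'etale. We choose the twist class so that the reduction at $p$ is non-split multiplicative, and the kernels have no non-zero real points. We also require that the reduction be split multiplicative exactly at the primes specified below.

\subsection{The cases $p=7$ and $p=13$}

Let $G\simeq(\ZZ/p\ZZ)^j$. At $2j$ primes we take the point close to the cusp where $\phi$ is the quotient of a Tate curve by $\mu_p$. Each of these primes contributes $1$ to $t$. So $t=2j$, and the Main Theorem gives the result.

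\subsection{The case $p=5$}

Let $G\simeq(\ZZ/25\ZZ)^j\oplus(\ZZ/5\ZZ)^{j'}$. We now have a chain
\[
E''\xrightarrow{\ \phi'\ }E'\xrightarrow{\ \phi\ }E.
\]
At $2j+j'$ primes we take the point close to the cusp where the kernel of $\phi\phi'$ is $\mu_{25}$. There the Tamagawa numbers of $E''$, $E'$, $E$ are in the ratio $1:5:25$. At $j'$ further primes, congruent to $1$ modulo $5$, we take it close to a cusp defined over $\QQ(\mu_5)$. There the ratio is $1:5:1$. Hence on our twist class
\[
t(\phi_d)=2j,\qquad t(\phi'_d)=2j+2j'.
\]

Take $d$ as in the Main Theorem, and write $\Sh'$ and $\Sh''$ for the $5$-primary parts of the Tate--Shafarevich groups of $E'_d$ and $E''_d$. We have $E'_d[5]=E'_d[\phi_d]\oplus E'_d[\hat\phi'_d]$, and all of $\Sel^5(E'_d/\QQ)=\Sh'$ comes from the first summand. So $\Sel^{\hat\phi'_d}(E'_d/\QQ)=0$, and $\hat\phi'_d:\Sh'\to\Sh''$ is injective.

By Cassels--Tate duality, $\phi'_d:\Sh''\to\Sh'$ is then surjective. Its kernel has order $5^{2j+2j'}$, by Theorem \ref{th:Cassels}. Thus $\Sh''$ has order $5^{4j+2j'}$, and $5\Sh''\simeq\Sh'\simeq(\ZZ/5\ZZ)^{2j}$. It follows that
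\[
\Sh''\simeq(\ZZ/25\ZZ)^{2j}\oplus(\ZZ/5\ZZ)^{2j'}\simeq G\times G.
\]
This proves Corollary \ref{cor:groups}. \qed

\end{document}
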